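\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Definable subgroups of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A subgroup is \textit{definable} if it is the solution set of a first-order formula with coefficients. We show that every non-elementary definable subgroup of an acylindrically hyperbolic group $G$ lies between the centralizer and the normalizer of a finite subgroup, and hence is algebraic. No restriction is placed on quantifiers, torsion, or the number of generators. The proof rests on a linear bound for the lengths of witnesses of first-order formulas. As a further application, $G$ is an elementary submodel of $G\ast\mathbb Z$ whenever $G$ has no non-trivial finite normal subgroup.
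\end{abstract}

\hspace{3mm}\textbf{MSC Subject Classification:} 20F70, 20F67, 20E08, 03C60.

\tableofcontents

\section{Introduction}

Let $G$ be a group. A \textit{formula with coefficients in $G$} is built from finitely many equations over $G$ by means of $\wedge,\vee,\neg$ and the quantifiers $\forall,\exists$, which range over elements of $G$. It is \textit{positive} if $\neg$ does not occur in it.

\begin{defn}
A subset of $G$ is \textit{(positively) definable} if it is the set of solutions of a (positive) formula with coefficients in $G$ and one free variable. It is \textit{algebraic} if it is an intersection of finite unions of solution sets of equations in one variable.
\end{defn}

\begin{ex}\label{ex}
Let $K\le G$ be finite. Then $C_G(K)$ has finite index in $N_G(K)$. Every subgroup between the two is therefore a finite union of cosets of $C_G(K)$, and is both algebraic and definable.
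\end{ex}

Malcev asked which subgroups of a free group are definable. Kharlampovich and Myasnikov \cite{KM13} and Perin, Pillay, Sklinos and Tent \cite{PPST} proved that proper definable subgroups of torsion-free hyperbolic groups are cyclic. (See \cite{KM13} for related work of Bestvina and Feighn on free groups.) These proofs depend on the theory developed to solve Tarski's problem \cite{KM06,S06,S09}. We consider the much larger class of acylindrically hyperbolic groups, which includes non-elementary hyperbolic groups with torsion, most mapping class groups, and $Out(F_n)$ for $n\ge2$; see \cite{Osin}.

\begin{defn}
An isometric action is \textit{acylindrical} if for every $r$ there are $R,N$ such that no more than $N$ elements move each of two given points at distance at least $R$ by at most $r$. A subgroup $H\le G$ is \textit{non-elementary} if it has more than two limit points for some acylindrical action of $G$ on a hyperbolic space. The group $G$ is \textit{acylindrically hyperbolic} if it is a non-elementary subgroup of itself.
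\end{defn}

In this class, Jacobson \cite{J} proved that Example \ref{ex} accounts for all non-elementary \textit{algebraic} subgroups. Our main result is that quantifiers and negations produce no others.

\begin{thm}\label{main}
Let $H$ be a non-elementary subgroup of an acylindrically hyperbolic group $G$. The following are equivalent.
\begin{itemize}
\item[(a)] $H$ is definable.
\item[(b)] $H$ is algebraic.
\item[(c)] $H$ is an intersection of a family of definable subgroups and positively definable sets.
\item[(d)] $C_G(K)\le H\le N_G(K)$ for some finite subgroup $K\le G$.
\end{itemize}
\end{thm}

This contains the main theorem of \cite{J}, which is (b)$\Leftrightarrow$(d), and the result of \cite{KM13,PPST} quoted above. It follows from a statement about arbitrary definable sets containing $H$ (Theorem \ref{strong}). The same argument gives the next theorem. Admissible generating sets are defined in Subsection \ref{adm}. Every acylindrically hyperbolic group has one, and in a non-elementary hyperbolic group every finite generating set is admissible.

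\begin{thm}\label{linear}
Let $|\cdot|$ be the word length for an admissible generating set of $G$. For every formula $\psi(x_1,\dots,x_n,y)$ there is a constant $D$ such that, whenever $\psi(g_1,\dots,g_n,y)$ has a solution $y\in G$, it has one with $|y|\le D(1+\max_i|g_i|)$.
\end{thm}

The following applications are proved in Section \ref{appl}. We write $P\prec P'$ if $P\le P'$ and the two groups satisfy the same sentences with coefficients in $P$.

\begin{cor}\label{normal}
Let $G$ be acylindrically hyperbolic, with maximal finite normal subgroup $K$. A definable subgroup which contains an infinite normal subgroup of $G$ contains $C_G(K)$. In particular, if $K=1$, then $G$ has no proper definable subgroup of finite index and no proper non-trivial definable normal subgroup.
\end{cor}

\begin{cor}\label{free}
A proper definable subgroup of a free product of two non-trivial groups is infinite cyclic, infinite dihedral, or conjugate into a factor.
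\end{cor}

\begin{thm}\label{tarski}
Let $G$ be acylindrically hyperbolic, with maximal finite normal subgroup $K$. Then $G\prec G\ast_K(K\times\mathbb Z)$.
\end{thm}

Andr\'e and Fruchter \cite{AF} proved that this inclusion preserves $\exists\forall\exists$-sentences, leaving the general case open. For free groups, Theorem \ref{tarski} is the solution of Tarski's problem on elementary equivalence, due to Sela \cite{S06} and to Kharlampovich and Myasnikov \cite{KM06}. For torsion-free hyperbolic groups it is due to Sela \cite{S09}. We do not use these results, and we obtain neither quantifier elimination nor decidability.

Our main external input is the structure theory of actions on real trees. In a nonstandard extension of $G$, the elements of length $O(\lambda)$ act transitively on a real tree. A back-and-forth argument shows that any witness of a formula can be replaced by one which is a finite product of periodic pieces, surface pieces and generic pieces. Such a witness can be shortened by an automorphism. Applying this to a \textit{shortest} witness, we only have to consider one scale, and thus one real tree, at a time. This takes the place of the iterative procedures in \cite{KM06,S06}. The shortening of surface pieces is due to Rips and Sela \cite{RS}, and the use of generic words goes back to Merzlyakov \cite{Mer}.

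\section{Preliminaries}

\subsection{Groups acting on hyperbolic spaces}

Call a generating set $X$ of $G$ \textit{acylindrical} if the Cayley graph $\Gamma(G,X)$ is hyperbolic and $G$ acts on it acylindrically and non-elementarily. By \cite[Prop.~3.1]{J}, each non-elementary subgroup acts non-elementarily on some such Cayley graph. Two elements are \textit{commensurable} if they have conjugate non-zero powers.

\begin{lem}\label{ah}
The following hold for the action on $\Gamma(G,X)$, where $X$ is acylindrical.
\begin{itemize}
\item[(a)] \textup{(\cite[Thm.~1.1]{Osin})} A subgroup with unbounded orbits is virtually cyclic or acts non-elementarily.
\item[(b)] \textup{(\cite[\S6.1]{DGO}, \cite[Lem.~6.8]{Osin})} A loxodromic element $g$ lies in a unique maximal virtually cyclic subgroup $E(g)$. This subgroup is hyperbolically embedded and self-normalizing, contains the centralizers of all non-zero powers of $g$, and has a cyclic subgroup of index bounded independently of $g$. Given $r$ and finitely many pairwise non-commensurable loxodromics $g_i$, the $r$-neighborhoods of distinct left cosets of the $E(g_i)$ have intersections of uniformly bounded diameter.
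\item[(c)] \textup{(\cite[Lems.~5.5, 5.6]{Hull})} If $H$ acts non-elementarily, there is a largest finite subgroup $K_G(H)$ of $G$ normalized by $H$. There are non-commensurable loxodromics $a_0,a_1\in H$ with $E(a_i)=\langle a_i\rangle\times K_G(H)$.
\end{itemize}
\end{lem}

\subsection{Nonstandard extensions}

Fix an acylindrical generating set, with word length $|\cdot|$. Let $M={}^*G$ be the extension of $G$ in a $\mathfrak c^+$-saturated nonstandard universe, where $\mathfrak c=2^{\aleph_0}$. Thus first-order statements about standard objects transfer to their extensions; in particular $G\prec M$. Moreover, a finitely satisfiable family of at most $\mathfrak c$ internal conditions, each involving finitely many of at most $\mathfrak c$ unknowns, has a solution. Unless marked as internal, the words ``finite'' and ``generated'' have their ordinary meaning.

A \textit{scale} is an infinite $\lambda\in{}^*\mathbb N$. A number $n$ is \textit{small} if $n/\lambda$ is infinitesimal. Let $\|g\|\in[0,\infty]$ be the standard part of $|g|/\lambda$, and put
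\[
A=\{g\in M:\|g\|=0\},\qquad B=\{g\in M:\|g\|<\infty\},\qquad T=B/A .
\]
We add the subscript $\lambda$ when necessary. Note that $G\le A$. With the metric $d(gA,hA)=\|g^{-1}h\|$, the space $T$ is an asymptotic cone of $\Gamma(G,X)$, hence a real tree. The group $B$ acts transitively on $T$, and $A$ is the stabilizer of the base point $o$.

Arcs are non-degenerate, and their stabilizers are pointwise stabilizers. Stabilizers of other subtrees are setwise. For $e\in B$ put $I_e=[o,eo]$ and $K_e=A\cap eAe^{-1}$, so that $K_e$ is the stabilizer of $I_e$.

\subsection{Groups acting on real trees}

Two subtrees \textit{overlap} if they share an arc. A \textit{transverse family} is an invariant family of non-degenerate subtrees, no two of which overlap. It is a \textit{transverse covering} if its members are closed and every arc is covered by finitely many of them. A point lying in two members is then called an \textit{attaching point}. A \textit{morphism} of trees is a map under which each arc splits into finitely many isometrically embedded subarcs. A \textit{free splitting relative to} a family $\mathcal H$ of subgroups is an action on a simplicial tree with trivial edge stabilizers and no global fixed point, in which each member of $\mathcal H$ is elliptic.

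An action of $S$ on a non-degenerate tree $Y$ is \textit{indecomposable} if, for any arcs $I,J\subseteq Y$, the arc $J$ is covered by a finite sequence of translates of $I$ in which consecutive terms overlap.

\begin{lem}[{\cite[Lem.~1.19 and the proof of Lem.~1.18]{Gui}}]\label{indec}
An indecomposable action is minimal and has dense orbits, and its image under an equivariant morphism is indecomposable. If a subgroup $S$ acts indecomposably on a subtree $Y$ which overlaps a member $Y'$ of a transverse family, then $Y\subseteq Y'$ and $S$ preserves $Y'$.
\end{lem}

An action is \textit{axial} if it is an action on a line with dense orbits. It is of \textit{Seifert type} if it is the action of the fundamental group of a compact conical hyperbolic $2$-orbifold on the tree dual to an arational measured foliation. We use the following standard facts. An action of Seifert type is indecomposable, its tree is not a line, its arc stabilizers are trivial, and its non-trivial point stabilizers are the boundary subgroups and the maximal finite subgroups. The orbifold group has Euler characteristic at most $-1/42$ and has no free splitting relative to its boundary subgroups. By contrast, a finitely generated subgroup of infinite index which is not virtually cyclic splits freely relative to its intersections with the boundary subgroups.

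\begin{thm}[{\cite{LP}, \cite[Prop.~1.25]{Gui}}]\label{resolve}
Let a finitely generated group $\Gamma_0$ act minimally on a non-degenerate real tree $T_0$. Let $o\in T_0$ and let $Z\subseteq\Gamma_0$ be finite. There are an action of a group $\Gamma$ on a real tree $T'$, a homomorphism $\rho:\Gamma\to\Gamma_0$, an equivariant morphism $p:T'\to T_0$, a point $o'\in p^{-1}(o)$ and elements $\tilde z\in\rho^{-1}(z)$ for $z\in Z$, such that:
\begin{itemize}
\item[(a)] $d(o',\tilde zo')=d(o,zo)$, and $\tilde z_1\tilde z_2=\tilde z_3$ whenever $z_1z_2=z_3$ in $Z$.
\item[(b)] $T'$ has a transverse covering with finitely many orbits of members, and of pairs consisting of a member and an attaching point in it. Each member is either an arc without interior branch points, or a subtree whose stabilizer is finitely generated and acts indecomposably.
\end{itemize}
\end{thm}

Here $T'$ is a sufficiently late term of a sequence of geometric actions converging strongly to $T_0$.

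\begin{thm}[{Rips, Sela; see \cite[Thm.~5.1]{Gui}}]\label{rips}
Let a finitely generated group act minimally, with trivial arc stabilizers, on a non-degenerate real tree. Suppose that it has no free splitting relative to some finite family of elliptic subgroups. Then the tree has a transverse covering by subtrees on which the actions of the stabilizers are axial or of Seifert type.
\end{thm}

(The simplicial pieces allowed in \cite{Gui} would give a relative free splitting.)

\begin{thm}[{\cite[Thm.~5.3]{Hor}}]\label{horbez}
Let a countable group $S=G_1\ast\dots\ast G_k\ast F_n$, with $k+n\ge2$, act minimally on a real tree $Y$, with trivial arc stabilizers and with each $G_i$ elliptic. Then there are simplicial metric $S$-trees $\Delta_m$, with trivial edge stabilizers and with each $G_i$ elliptic, which admit equivariant $1$-Lipschitz maps to $Y$ and whose translation length functions converge pointwise to that of $Y$.
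\end{thm}

\begin{thm}[{\cite[Prop.~5.2]{RS}, \cite[\S4]{WR}}]\label{shorten}
Let $S$ have an action of Seifert type on $Y$, and let $v\in Y$. There are automorphisms $\phi_n$ of $S$, preserving the conjugacy classes of boundary subgroups, such that $d(v,\phi_n(s)v)\to0$ for every $s\in S$.
\end{thm}

\section{Proof of the main result}

\subsection{Constructing an admissible action}\label{adm}

We first choose a word metric in which torsion is under control.

\begin{defn}
An acylindrical generating set is \textit{admissible} if, for every scale and every $e\in B\setminus A$ with $K_e$ finite, some element of $A$ conjugates $K_e$ into $G$.
\end{defn}

This is automatic if $G$ is torsion-free. It also holds if the generating set is finite. Indeed, conjugating by an approximate center of the finite set $K_e\subseteq A$ moves $K_e$ into a ball of standard radius, and such a ball lies in $G$.

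\begin{prop}\label{action}
Every non-elementary subgroup $H\le G$ acts non-elementarily on $\Gamma(G,X)$ for some admissible generating set $X$.
\end{prop}

\begin{proof}
Put $K=K_G(H)$. By Lemma \ref{ah}, there is $h\in H$ such that $E=E(h)=\langle h\rangle\times K$ is hyperbolically embedded. Let $\mathcal P$ be the projection complex of \cite[\S5.1]{BBFS} with vertex set $G/E$, for a large threshold. It is defined by invariant functions $d_Y$, $Y\in G/E$, which measure distances between projections to $Y$ in a proper metric. By \cite[Thms.~3.5, 3.9]{BBFS}, $\mathcal P$ is a quasi-tree on which $G$ acts acylindrically. By \cite[Prop.~2.3, Cor.~2.5, Lem.~3.6, Cor.~3.7]{BBFS}, it has an invariant family of embedded \textit{standard paths} $\sigma(u,w)$ with these properties:
\begin{itemize}
\item subpaths of standard paths are standard;
\item $\sigma(u,w)$ has length at most $2d(u,w)$;
\item all but at most two vertices of $\sigma(u,w)$ lie in $\sigma(u,v)\cup\sigma(v,w)$.
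\end{itemize}
Let $X=\{g:d(E,gE)\le1\}$. Then $|g|$ and $d(E,gE)$ differ by at most $1$.

Choose $a\in H\setminus E$ and put $u=h^n$, $v=ah^na^{-1}$, with $n$ large. In the sequence $E,\ aE,\ vE,\ vuaE,\ vuvE,\dots$ the two neighbors of each interior term have distant projections to it. By \cite[Lem.~2.4, Cor.~3.7]{BBFS} the sequence is unbounded. So $H$ has unbounded orbits. Since $H$ is not virtually cyclic, it acts non-elementarily by \cite[Thm.~1.1]{Osin}.

Now let $e\in B\setminus A$ with $K_e$ finite, and let $\sigma$ be the internal standard path from the base vertex $v_0$ to $ev_0$. Each $k\in K_e$ moves both endpoints a small distance. Applying the third property twice, we see that $k\sigma$ omits only a small number of vertices of $\sigma$. The same is then true of the $K_e$-invariant set $\Sigma=\bigcap_{k\in K_e}k\sigma$. So the first vertex of $\Sigma$ is $av_0$ for some $a\in A$, and the last is at small distance from $ev_0$. By the first property, $K_e$ preserves betweenness on $\Sigma$. It cannot exchange the two extreme vertices, as $K_e\le A$ and $e\notin A$. Hence $a^{-1}K_ea$ is a finite subgroup of ${}^*E\cong{}^*\mathbb Z\times K$, and so lies in $K$.
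\end{proof}

From now on we fix an admissible generating set and a scale $\lambda$.

\subsection{Three families of subtrees}

\begin{lem}\label{periodic}
The finite arc stabilizers of $T$ have bounded order. There is a transverse family of lines, called \textup{periodic}, such that an arc has infinite stabilizer if and only if it lies in a periodic line. The stabilizer $S$ of a periodic line through $o$ has the form $Q\rtimes(S\cap A)$, where $Q\cong\mathbb R$ acts as the group of translations and every element of $S$ centralizes or inverts $Q$.
\end{lem}

\begin{proof}
Represent an arc $J$ by an internal geodesic $\gamma$, and let $B_J$ be the stabilizer of $J$. Each $g\in B_J$ moves the ends of $\gamma$ a small distance. By thinness of quadrilaterals there is a small shift $\tau(g)$ such that $d(g\gamma(t),\gamma(t+\tau(g)))\le D$ whenever $\gamma(t)$ is not at small distance from an end. Here $D$ is standard and depends only on the hyperbolicity constant. Thus $\tau$ is additive up to an error of $3D$. By acylindricity, for standard $r$ the number of $g\in B_J$ with $|\tau(g)|\le r$ has a standard bound independent of $J$.

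If $B_J$ is finite, then $|\tau|\le3D$, which gives the first assertion. In general, for $c,g\in B_J$ the commutators $c^{-i}gc^ig^{-1}$, $i\in\mathbb N$, have uniformly bounded shift, so two of them coincide. Hence
\begin{equation}\label{comm}
g\text{ commutes with a positive power of }c.
\end{equation}

Suppose that $B_J$ is infinite. Then it contains an element $c$ whose shift is much larger than $D$ and the hyperbolicity constant. Such an element is internally loxodromic. By Lemma \ref{ah}(b), after passing to a standard power we may assume that every element of $E(c)$ centralizes or inverts $c$. Joining successive points of the internal $c$-orbit of the midpoint of $\gamma$ gives a quasi-geodesic with standard constants. Its image in $T$ is a line $\ell$ fixed by $c$. The internal powers of $c$ lying in $B$ act transitively on $\ell$ by translations. A point at distance $r$ from the quasi-geodesic is moved by $c$ at least $2r$, up to a standard error. So $\ell$ is the whole fixed set of $c$. In particular $J\subseteq\ell$, and $E(c)\cap B$ preserves $\ell$. We call the lines obtained in this way periodic.

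If the line $\ell'$ of $c'$ overlaps $\ell$, then $E(c')=E(c)$ by \eqref{comm}. The group $E(c)\cap B$ is then transitive on both lines, so $\ell'=\ell$. Taking for $c'$ a conjugate of $c$, we also see that the stabilizer of $\ell$ is $S=E(c)\cap B$.

Finally let $o\in\ell$. The elements $c^n\in B$ with $n$ divisible by every standard positive integer form a $\mathbb Q$-vector space. It maps onto the group $\mathbb R$ of translations, since exponents can be rounded to multiples of $m!$, where $m$ is infinite and $m!\,|c|$ is small. Let $Q$ be the image of a linear section.
\end{proof}

\begin{lem}\label{stable}
Let $S\le B$ preserve a subtree $Y\subseteq T$. If the action is axial, then $Y$ is a periodic line. If it is indecomposable and $Y$ is not contained in a periodic line, then all arcs of $Y$ have the same finite stabilizer in $B$.
\end{lem}

\begin{proof}
In the axial case, for every arc of $Y$ and every $n$, infinitely many elements move both endpoints by less than $1/n$. By saturation the arc has infinite stabilizer.

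In the second case, all arcs of $Y$ have finite stabilizer by Lemmas \ref{indec} and \ref{periodic}. Choose an arc $I\subseteq Y$ whose stabilizer has maximal order. All its subarcs have the same stabilizer, so overlapping translates of $I$ have equal stabilizers. By indecomposability, all subarcs of any arc of $Y$ have the same stabilizer. Since any two arcs of $Y$ overlap a common arc, the claim follows.
\end{proof}

A \textit{Seifert subtree} is a subtree of $T$ on which some subgroup of $B$ acts with finite kernel, the induced faithful action being of Seifert type. Let $\mathcal R$ consist of all periodic lines and all Seifert subtrees. The growth argument in the next proof is in the spirit of \cite{GLP}.

\begin{lem}\label{seifert}
The family $\mathcal R$ is transverse. The full stabilizer of a Seifert subtree acts on it with finite kernel, and the induced faithful action is of Seifert type.
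\end{lem}

\begin{proof}
Let $Y$ be a Seifert subtree with group $S_0$, and let $N$ be the common finite stabilizer of its arcs. Suppose that $b_1Y,\dots,b_kY$ overlap $Y$. Put $S_1=\langle S_0,N,b_1,\dots,b_k\rangle$ and $Y_1=S_1Y$. Any two $S_1$-translates of $Y$ are joined by a finite chain of overlapping translates, so $S_1$ acts indecomposably on the subtree $Y_1$. By Lemma \ref{stable}, $N$ is normal in $S_1$ and $\bar S_1=S_1/N$ acts with trivial arc stabilizers. Let $\bar S_0\le\bar S_1$ be the image of $S_0$.

We claim that $\bar S_1$ has no free splitting relative to the boundary subgroups of $\bar S_0$. In such a splitting $\bar S_0$ would fix a vertex $v$, and some $b=b_i$ would move $v$. At most one $s_*\in\bar S_0$ takes the first edge of $[v,bv]$ to the first edge of $[v,b^{-1}v]$. For $s_1,\dots,s_n\in\bar S_0\setminus\{s_*\}$, the geodesic from $v$ to $s_nb\cdots s_1bv$ is a concatenation of $n$ translates of $[v,bv]$, and it determines $s_n,\dots,s_1$ in turn. So these products are pairwise distinct.

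Choose an arc $J\subseteq Y\cap b^{-1}Y$ and three disjoint subarcs of $J$. Finitely many $\bar S_0$-translates of each subarc cover $bJ$. Hence there is a finite set $U\subseteq\bar S_0\setminus\{s_*\}$ such that each point of $bJ$ is sent into $J$ by at least two elements of $U$. As $\bar S_1$ is countable with trivial arc stabilizers, some $w\in J$ has trivial stabilizer. Applying $n$ maps $sb$, $s\in U$, in succession while staying in $J$, we reach at least $2^n$ distinct points from $w$. But in a coordinate on $J$ these finitely many maps have the form $t\mapsto\pm t+\tau_s$, so the number of points reached is polynomially bounded in $n$. This proves the claim.

By Theorem \ref{rips} and Lemma \ref{indec}, the action of $\bar S_1$ on $Y_1$ is of Seifert type. The boundary subgroups of $\bar S_0$ are infinite and elliptic, so they lie in boundary subgroups of $\bar S_1$. As $\bar S_0$ does not split freely relative to them, it has finite index in $\bar S_1$, and this index is at most $42|\chi(\bar S_0)|$. The two groups have the same minimal subtree, so $Y_1=Y$. Thus the translates of $Y$ form a transverse family. Since the index is bounded, $S_1$ is the full stabilizer of $Y$ for a suitable choice of the $b_i$.

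The stabilizer of every member of $\mathcal R$ acts indecomposably on it. By Lemma \ref{indec}, two overlapping members contain each other.
\end{proof}

The third family comes from words of Merzlyakov's kind. Let $\mathcal F$ be a set of representatives of the conjugacy classes of finite subgroups $F\le G$ such that $C_G(F)$ acts non-elementarily and $K_G(C_G(F))=F$. For each $F\in\mathcal F$, fix non-commensurable loxodromics $a_0,a_1$ with $E(a_i)=\langle a_i\rangle\times F$, using Lemma \ref{ah}(c). Put $m=\lfloor\lambda^{1/4}\rfloor$. For $1\le j\le m$ and $k\in{}^*\mathbb N$, consider the internal product
\[
w_{F,j,k}=\prod_{i=1}^k a_{i\bmod 2}^{\,m(im+j)} .
\]
We call its factors \textit{blocks}. There are uncountably many indices $j$. The exponents are infinite, and those for distinct pairs $(i,j)$ differ by an infinite amount.

Since $a_0$ and $a_1$ are independent loxodromics, the path spelled by the blocks is an internal quasi-geodesic with standard constants. Its blocks at distance $O(\lambda)$ from $1$ have length $O(\lambda^{3/4})$. It therefore defines a ray $Y_{F,j}\subseteq T$ starting at $o$, every point of which has the form $w_{F,j,k}o$. For each real $t\ge0$, choose $g_{F,j}(t)$ among the $w_{F,j,k}$ with $\|g_{F,j}(t)\|=t$, taking $g_{F,j}(0)=1$. These elements centralize $F$, so $F$ fixes the ray. The translates of the $Y_{F,j}$ are the \textit{generic rays}.

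\begin{lem}\label{rays}
\begin{itemize}
\item[(a)] If $b\in B$ and $bY_{F,j}$ overlaps $Y_{F',j'}$, then $F=F'$, $j=j'$ and $b\in F$.
\item[(b)] The members of $\mathcal R$ and the generic rays together form a transverse family $\mathcal Y$.
\item[(c)] If $e\in B\setminus A$ and $K_e$ is finite, then $e=ae_0a'$, where $a,a'\in A$, $K_{e_0}\in\mathcal F$, and $e_0$ centralizes $K_{e_0}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The two quasi-geodesics stay within a standard distance of each other along subpaths containing infinitely many blocks. Each block has infinite length and runs along a coset of one of the groups ${}^*E(a_i)$, and consecutive blocks run along different cosets. Loxodromics chosen for different members of $\mathcal F$ are non-commensurable. By Lemma \ref{ah}(b), each interior block of one subpath therefore lies along the same coset as a block of the other, and their endpoints agree up to a standard distance. So $F=F'$ and the two exponents differ by a finite amount. Thus the two blocks have the same indices $(i,j)$. Applying this to two consecutive blocks shows that $b$ preserves both $w\,{}^*E(a_0)$ and $w\,{}^*E(a_1)$ for some $w=w_{F,j,k}$. Hence $b\in wFw^{-1}=F$.

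(b) By (a), the generic rays form a transverse family with finite stabilizers. Now use Lemmas \ref{indec} and \ref{seifert}.

(c) Apply admissibility to $e$ and to $e^{-1}$. After multiplying $e$ on both sides by elements of $A$, we may assume that $F=K_e$ and $e^{-1}Fe=K_{e^{-1}}$ lie in $G$. By transfer, some $u\in G$ satisfies $u^{-1}ku=e^{-1}ke$ for all $k\in F$. Replacing $e$ by $eu^{-1}$, we have $e\in{}^*C_G(F)$. In particular $C_G(F)$ is unbounded.

By transfer again, a finite or cyclic subgroup of $G$ normalized by $C_G(F)$ is normalized by $e$, and so lies in $K_e=F$. It follows that $C_G(F)$ is not virtually cyclic, so it acts non-elementarily, and that $K_G(C_G(F))=F$. A final conjugation by an element of $G$ puts $F$ in $\mathcal F$.
\end{proof}

\subsection{Convex subgroups}

A product $b_1\cdots b_n$ in $B$ is \textit{reduced} if $\|b_1\cdots b_n\|=\sum\|b_i\|$. A set $W=W^{-1}$ with $A\subseteq W\subseteq B$ is \textit{hereditary} if it contains the factors of every reduced product whose value is in $W$. A hereditary subgroup $L$ is called \textit{convex}. In that case $T_L=Lo$ is a subtree with stabilizer $L$, and distinct translates of $T_L$ are disjoint.

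A map $f$ from a hereditary set $W$ to a group is \textit{multiplicative} if $f(w^{-1})=f(w)^{-1}$ for all $w\in W$, and $f(uv)=f(u)f(v)$ for all reduced products $uv\in W$. A map is \textit{isometric} if it preserves $\|\cdot\|$.

\begin{lem}\label{present}
Let $W$ be hereditary.
\begin{itemize}
\item[(a)] The group $\langle W\rangle$ is convex, and each of its elements is a reduced product of elements of $W$.
\item[(b)] Every multiplicative map on $W$ extends to a homomorphism on $\langle W\rangle$.
\item[(c)] An isometric bijection $W\to W'$ of hereditary sets which is multiplicative in both directions extends to an isometric isomorphism $\langle W\rangle\to\langle W'\rangle$.
\end{itemize}
\end{lem}

\begin{proof}
If $g\in\langle W\rangle$, then $I_g$ is covered by finitely many translates of segments $I_w$, $w\in W$. If $bo$ and $b'o$ lie in one such translate, then $b^{-1}b'\in W$. Subdividing $I_g$ gives (a).

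For (b), set $f(g)=f(w_1)\cdots f(w_n)$ for a reduced product $g=w_1\cdots w_n$ with $w_i\in W$. The partial products form a sequence $1=b_0,\dots,b_n=g$ such that the points $b_io$ move monotonically along $I_g$. Any two such sequences can be merged into a third, and refinement does not change the value. So $f$ is well defined. Given $g,h\in\langle W\rangle$, choose $u$ such that $uo$ is the median of $o,go,gho$. Then we have reduced products $g=uv$, $h=v^{-1}w$, $gh=uw$, whence $f(g)f(h)=f(gh)$.

Part (c) follows from (a) and (b).
\end{proof}

For a subtree $Y$ put $\widetilde Y=\{b\in B:bo\in Y\}$. For a non-empty family $\mathcal Z$ of subtrees, the set
\[
W(\mathcal Z)=\{b^{-1}b':b,b'\in\widetilde Y\text{ for some }Y\in\mathcal Z\}
\]
is hereditary. We obtain convex subgroups
\[
R=\langle W(\mathcal R)\rangle\ \le\ B^\circ=\langle W(\mathcal Y)\rangle .
\]
Every member of $\mathcal R$ lies in a translate of $T_R$, and $K_e$ is finite for all $e\in B\setminus R$. Our goal is to show that $B^\circ\prec M$.

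\begin{lem}\label{intrinsic}
An isometric isomorphism $f:L\to L'$ of convex subgroups maps $L\cap R$ onto $L'\cap R$.
\end{lem}

\begin{proof}
Clearly $f(A)=A$. By symmetry and Lemma \ref{present}(a), it suffices to show that $f(w)\in R$ when $w\in L\setminus A$ and $I_w\subseteq Y\in\mathcal R$. By Lemma \ref{indec}, $Y$ lies in $T_L$ and its stabilizer lies in $L$. The map $f$ induces an equivariant isometry $T_L\to T_{L'}$. The image of $Y$ contains $I_{f(w)}$, and it is either a Seifert subtree or a line with infinite arc stabilizers.
\end{proof}

The group $B^\circ$ can be modified along one orbit of $\mathcal Y$ at a time. For $Y\in\mathcal Y$, put $P_Y=\langle W(\mathcal Y\setminus BY)\rangle$, where $BY$ denotes the orbit of $Y$.

\begin{lem}\label{twist}
Let $Y\in\mathcal Y$ have stabilizer $S$, and let $\Lambda$ be a group containing $P_Y$. Suppose that a homomorphism $\phi:S\to\Lambda$ and a map $\theta:\widetilde Y\to\Lambda$ satisfy
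\[
\theta(sba)=\phi(s)\theta(b)a\qquad(s\in S,\ b\in\widetilde Y,\ a\in A).
\]
Then there is a homomorphism $B^\circ\to\Lambda$ which is the identity on $P_Y$ and sends $b^{-1}b'$ to $\theta(b)^{-1}\theta(b')$ for $b,b'\in\widetilde Y$. If $\Lambda=B^\circ$, $\phi\in Aut(S)$ and $\theta$ is a permutation of $\widetilde Y$, it is an automorphism.
\end{lem}

\begin{proof}
Suppose that $b^{-1}b'=c^{-1}c'\notin A$ with $b,b',c,c'\in\widetilde Y$. Then $s=cb^{-1}$ moves an arc of $Y$ into $Y$. So $s\in S$, $c=sb$ and $c'=sb'$, and the two prescribed values agree. If $b^{-1}b'\in A$, the prescribed value is $b^{-1}b'$. By transversality, $W(\{Y\})\cap W(\mathcal Y\setminus BY)=A$. We thus have a well-defined map on $W(\mathcal Y)$. It is multiplicative, because $bu\in\widetilde Y$ whenever $b^{-1}b'=uv$ is reduced. Apply Lemma \ref{present}(b). In the last case, $\phi^{-1}$ and $\theta^{-1}$ give the inverse.
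\end{proof}

\begin{prop}\label{shrink}
For every $y\in B^\circ$ and $\varepsilon>0$, there is an automorphism $\alpha$ of $B^\circ$ which fixes $A$ pointwise and satisfies $\|\alpha(y)\|<\varepsilon$.
\end{prop}

\begin{proof}
Write $y$ as a finite product of elements of $W(\mathcal Y)$. An automorphism from Lemma \ref{twist} preserves $W(\{Y\})$ and fixes the factors coming from other orbits. It therefore suffices to find, for one $Y$ in each orbit, pairs $(\phi_n,\theta_n)$ as in the last sentence of that lemma, and a point $v$, such that $\theta_n(b)o\to v$ for every $b\in\widetilde Y$.

For $Y=Y_{F,j}$, take $\phi_n=\mathrm{id}$ and $\theta_n(g_{F,j}(t)a)=g_{F,j}(t/n)a$ for $a\in A$.

For a periodic line through $o$ we have $\widetilde Y=QA$. Put $\theta_n(qa)=q^{1/n}a$, and let $\phi_n$ be the restriction of $\theta_n$ to $S=Q\rtimes(S\cap A)$.

Now let $Y$ be a Seifert subtree, let $N$ be the finite kernel of the action of $S$, and fix $v\in Y$. Call a sequence of automorphisms \textit{shrinking} if $d(v,\phi_n(s)v)\to0$ for all $s$. If a group of automorphisms contains a shrinking sequence, then so does each subgroup of finite index: pass to a subsequence in one right coset, and compose with a fixed automorphism. As in \cite[\S4]{WR}, we use this to deal with $N$, starting from Theorem \ref{shorten} for $S/N$.

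First, $S/N$ is finitely presented, so it has finitely many equivalence classes of extensions with kernel $N$. Hence a finite index subgroup of its automorphisms lifts to $S$. Second, lifts of automorphisms preserving the boundary classes permute the finitely many conjugacy classes of point stabilizers $S_w$, $w\in Y$. These stabilizers are virtually cyclic, so they have finite outer automorphism groups. We conclude that there is a shrinking sequence $\phi_n\in Aut(S)$ such that $\phi_n$ agrees on each $S_w$ with conjugation by some $s_{n,w}\in S$.

We may arrange that $s_{n,w}w\to v$ for each $w$. If there is $g\in S_w\setminus N$, then $s_{n,w}w$ is the only fixed point of $\phi_n(g)$ in $Y$, so its distance from $v$ is $\frac12d(v,\phi_n(g)v)$. If $S_w=N$, we are free to multiply $s_{n,w}$ on the left by elements of $C_S(N)$. This finite index subgroup has dense orbits, since its orbit closures partition the connected space $Y$ into finitely many closed sets.

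Let $w$ range over representatives of the $S$-orbits in $Y$, and put
\[
\theta_n(sb)=\phi_n(s)s_{n,w}b\qquad(s\in S,\ bo=w).
\]
Since $\phi_n(g)s_{n,w}=s_{n,w}g$ for $g\in S_w$, this is a well-defined permutation of $\widetilde Y$ with the required equivariance. Finally, $\theta_n(sb)o=\phi_n(s)s_{n,w}w\to v$.
\end{proof}

\subsection{Extending isomorphisms}

Let $L$ be a convex subgroup containing $R$. Form the multiple HNN extension
\[
\widehat L=\langle L,\ t_e\ (e\in B\setminus L)\mid t_e^{-1}kt_e=e^{-1}ke\ \ (k\in K_e)\rangle ,
\]
where $e^{-1}ke$ is regarded as an element of $A\le L$. Let $\pi:\widehat L\to B$ be the identity on $L$ and send $t_e$ to $e$. Give $l\in L$ the weight $\|l\|$ and $t_e^{\pm1}$ the weight $\|e\|$. The weight of a word is the sum of the weights of its letters. The next lemma says that $\pi$ has an almost isometric section over every finite set.

\begin{lem}\label{section}
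For every finite $Z\subseteq B$ and $\varepsilon>0$ there is a map $s:Z\to\widehat L$ such that:
\begin{itemize}
\item[(a)] $\pi s(z)=z$ for $z\in Z$, and $s(z)=z$ for $z\in Z\cap L$;
\item[(b)] $s(z_1)s(z_2)=s(z_3)$ whenever $z_1z_2=z_3$ in $Z$;
\item[(c)] $s(z)$ is represented by a word of weight at most $\|z\|+\varepsilon$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that a group $\Gamma$ acts on a set $V$, that $\rho:\Gamma\to B$ is a homomorphism, and that $p:V\to T$ is equivariant. A \textit{frame} at $v\in V$ is a pair $(v,b)$ with $bo=p(v)$. The group acts on frames by $\gamma(v,b)=(\gamma v,\rho(\gamma)b)$. A \textit{lift} over $V$ is a $\Gamma$-invariant function $\omega$ from pairs of frames to $\widehat L$ such that
\begin{gather*}
\omega(\xi,\eta)\,\omega(\eta,\zeta)=\omega(\xi,\zeta),\qquad \pi\omega((v,b),(v',b'))=b^{-1}b',\\
\omega((v,b),(v,ba))=a\quad(a\in A).
\end{gather*}
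The \textit{cost} of $(v,v')$ is the infimum of the weights of words representing $\omega((v,b),(v',b'))$. It does not depend on the frames.

Lifts can be glued. Suppose that $V$ is an invariant subset of a tree and contains the attaching points of a transverse covering. Suppose that, for one member $Y'$ in each orbit, we are given a lift over $V\cap Y'$ for the stabilizer of $Y'$. Translating these lifts and multiplying their values along segments gives a lift over $V$. The first identity persists because the incidence graph of members and attaching points is a tree.

We have two basic lifts, both of cost at most $d(p(v),p(v'))$.
\begin{itemize}
\item[(i)] If $p(V)$ lies in a translate of $T_L$, take $\omega((v,b),(v',b'))=b^{-1}b'\in L$.
\item[(ii)] Suppose that $V=\{v,v'\}$ is fixed pointwise by $\Gamma$ and that (i) does not apply. Choose frames $(v,b),(v',b')$, put $e=b^{-1}b'$, and set $\omega((v,ba),(v',b'a'))=a^{-1}t_ea'$. An element of $\Gamma$ multiplies $b$ on the right by some $k\in K_e$, and $b'$ by $e^{-1}ke$. So invariance follows from the relations of $\widehat L$.
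\end{itemize}
By gluing these, we get a lift over the vertices of any simplicial metric tree $\Delta$ which has an action without inversions and an equivariant $1$-Lipschitz map to $T$. Its cost is at most $d_\Delta$.

Now enlarge $Z$ by a non-trivial translation of a periodic line through $o$, so that $o$ lies in the minimal subtree of $\langle Z\rangle$. Apply Theorem \ref{resolve} to this subtree. Subdivide the arcs of the covering at their midpoints and at the points of $\Gamma o'$. Let $V$ consist of $\Gamma o'$, the endpoints of these arcs, and all attaching points. Each segment $[o',\tilde zo']$ is a finite concatenation of segments $[v,v']$, each lying in one member, with $v,v'\in V$. Call these finitely many pairs $(v,v')$, and their translates, \textit{relevant}. For any $\varepsilon'>0$ we construct a lift in which each relevant pair has cost at most $d(v,v')+\varepsilon'$.

Use (i) for the members mapped into a translate of $T_L$, and (ii) for the remaining arcs. Let $Y'$ be any other member. Put $Y=p(Y')$ and let $S\le B$ be the image of the stabilizer of $Y'$. Then $S$ is finitely generated and acts indecomposably on $Y$. By Lemma \ref{indec}, $Y$ overlaps no translate of $T_L$, and hence no member of $\mathcal R$. By Lemma \ref{stable}, the quotient $\bar S$ of $S$ by a finite kernel acts on $Y$ with trivial arc stabilizers.

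The set $V_Y=p(V\cap Y')$ consists of finitely many $\bar S$-orbits. Take a Grushko decomposition $\bar S=G_1\ast\dots\ast G_k\ast F_n$ relative to the stabilizers of its points. Each $G_i$ is elliptic in $Y$. Otherwise Theorem \ref{rips}, applied to the minimal subtree of $G_i$, and Lemma \ref{stable} would give a member of $\mathcal R$ inside $Y$.

For each orbit in $V_Y$ with trivial stabilizers, add to $\bar S$ a free factor $\mathbb Z$ fixing a point of that orbit. The enlarged group acts minimally, with trivial arc stabilizers, on a tree $Y^+$ made of copies of $Y$ glued at these points. Every point of $V_Y$ now has non-trivial stabilizer. Apply Theorem \ref{horbez}, counting the new factors among the elliptic ones. We obtain trees $\Delta_m$ and maps $q_m:\Delta_m\to Y^+$.

For $w\in V_Y$, let $\sigma_m(w)$ be the unique point of $\Delta_m$ fixed by the stabilizer of $w$. After subdivision, it is a vertex and there are no inversions. The map $\sigma_m$ is $\bar S$-equivariant, and $q_m\sigma_m(w)=w$. In a tree with trivial arc stabilizers, the distance between the fixed points of non-trivial elliptic elements $g,g'$ is half the translation length of $gg'$. Consequently
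\[
d(\sigma_m(w),\sigma_m(w'))\to d(w,w')\qquad(w,w'\in V_Y).
\]
Compose $q_m$ with the nearest point projection $Y^+\to Y$, and regard $\Delta_m$ as an $S$-tree. Pull the lift over its vertices back to $V\cap Y'$ by $\sigma_mp$. For large $m$ this has the required cost on relevant pairs.

Glue all these lifts and define $s(z)=\omega((o',1),(\tilde zo',z))$. Then $\pi s(z)=z$. Part (b) follows from invariance, and (c) holds when $\varepsilon'$ is small enough. Finally, let $z\in Z\cap L$. The map $p$ takes $[o',\tilde zo']$ isometrically onto $I_z\subseteq T_L$. So every member overlapping this segment was treated by (i), and $s(z)\in L$. Hence $s(z)=z$.
\end{proof}

\begin{defn}
For finite tuples $x,x'$ in $B$, write $x\sim x'$ if some isometric isomorphism between convex subgroups containing $R$ fixes $R$ pointwise and sends $x$ to $x'$.
\end{defn}

This relation is symmetric, and it has the following back-and-forth property.

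\begin{prop}\label{extend}
Let $x\sim x'$ and $y\in B$. Then $(x,y)\sim(x',y')$ for some $y'\in B$. If $x'$ is a tuple in $B^\circ$, then $y'$ can be chosen in any given internal set $\Omega\supseteq B^\circ$.
\end{prop}

\begin{proof}
For the first assertion, put $\Omega=M$. Let $f:L\to L'$ witness $x\sim x'$. By restriction, we may assume that $L$ and $L'$ are the smallest convex subgroups containing $R$ and the respective tuples.

For $c\in B\setminus R$ and $c'\in B$, put
\[
P(c,c')=\{a\in A:c'^{-1}ac\in A\}.
\]
This set is empty or a coset of $K_c$, so it is finite. By saturation there is a real number $\delta=\delta(c,c')$, with $0<\delta<\|c\|/10$, such that
\begin{equation}\label{gap}
\|a\|\le\delta\ \text{ and }\ \|c'^{-1}ac\|\le\delta\quad\Longrightarrow\quad a\in P(c,c').
\end{equation}
Closing up in countably many steps, choose a subgroup $C\le B$ of cardinality at most $\mathfrak c$ which contains $x$ and $y$, such that $Co$ is a subtree and $P(c,c')\subseteq C$ for all $c\in C\setminus R$, $c'\in C$. We look for a map $h:C\to M$ with these properties:
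\begin{itemize}
\item[(H1)] $h$ is a homomorphism and agrees with $f$ on $C\cap L$.
\item[(H2)] $\bigl||h(c)|/\lambda-\|c\|\bigr|<1/n$ for all $c\in C$ and all standard $n\ge1$.
\item[(H3)] For $c\in C\setminus R$ and $c'\in C$, every $a\in M$ for which both $|a|$ and $|h(c')^{-1}ah(c)|$ are at most $\delta(c,c')\lambda$ belongs to $P(c,c')$.
\item[(H4)] $h(y)\in\Omega$.
\end{itemize}
These are at most $\mathfrak c$ internal conditions on the unknowns $h(c)$. Steps 1 and 2 show that they are finitely satisfiable.

\smallskip\noindent\textit{Step 1: substituting generic elements.}
Given finitely many of the conditions, let $Z\subseteq C$ be a finite set containing $y$ and all the elements they involve. For each pair $(c,c')$ occurring in (H3) and each $a\in P(c,c')$, include also $a$, $ac$ and $c'^{-1}ac$. Take $s$ from Lemma \ref{section}, with $\varepsilon$ sufficiently small. The words in part (c) of that lemma involve finitely many letters $t_{e_1},\dots,t_{e_n}$. Together with $L$, they generate a multiple HNN extension $\widehat L_0\le\widehat L$.

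By Lemma \ref{present}(a), each arc of $T_{L'}$ is covered by finitely many members of $\mathcal R$ and translates of the segments $I_{x'_i}$. A segment overlaps only countably many members of a transverse family. So, with countably many exceptions $(F,j)$, no translate of $Y_{F,j}$ overlaps $T_{L'}$. Write $e_i=u_ie_i^0u_i'$ as in Lemma \ref{rays}(c), with $u_i,u_i'\in A$ and $F_i=K_{e_i^0}$. Choose distinct indices $j_i$ so that no $(F_i,j_i)$ is exceptional, and put
\[
g_i=u_i\,g_{F_i,j_i}(\|e_i\|)\,u_i'\in B^\circ .
\]
Then $\|g_i\|=\|e_i\|$, $K_{g_i}=K_{e_i}$, and $g_i^{-1}kg_i=e_i^{-1}ke_i$ for $k\in K_{e_i}$. Moreover:
\begin{equation}\label{generic}
\begin{gathered}
\text{no translate of }I_{g_i}\text{ overlaps }T_{L'};\\
\text{if }bI_{g_i}\text{ overlaps }I_{g_k},\text{ then }i=k\text{ and }b\in K_{g_i}.
\end{gathered}
\end{equation}
Since $f$ fixes $A$, it extends to a homomorphism $\hat f:\widehat L_0\to B$ with $t_{e_i}\mapsto g_i$. Let $\Lambda$ be its image.

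A word which is reduced in the sense of Britton's lemma is sent by $\hat f$ to a reduced product. To see this, consider the path in $T$ spelled by the image. By \eqref{generic}, two consecutive non-degenerate segments of this path can overlap only at a subword $g_i^{-1}ag_i$ with $a\in K_{e_i}$, or $g_iag_i^{-1}$ with $a\in e_i^{-1}K_{e_i}e_i$. Both are excluded. It follows that $\hat f$ is injective, and that $\|\hat f(w)\|$ is the weight of a Britton-reduced word for $w$. Put $r=\pi\hat f^{-1}:\Lambda\to B$. Then:
\begin{itemize}
\item[(i)] $r$ is a homomorphism which fixes $A$ and does not increase $\|\cdot\|$.
\item[(ii)] If $w,w'\in\Lambda$, $b\in B$ and $bI_w$ overlaps $I_{w'}$, then $b\in\Lambda$.
\item[(iii)] If $w\in\Lambda$ and $u\in\ker r$ fixes an arc of $I_w$, then $u=1$.
\end{itemize}
Indeed, $I_w$ and $I_{w'}$ are covered by finitely many $\Lambda$-translates of $T_{L'}$ and of the $I_{g_i}$. So (ii) follows from \eqref{generic} and the disjointness of distinct translates of $T_{L'}$. The same covering shows that the element $u$ in (iii) is conjugate in $\Lambda$ into $A$, on which $r$ is injective.

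Define $h_Z=\hat fs:Z\to\Lambda$. Then $rh_Z=\mathrm{id}$, and so $\|c\|\le\|h_Z(c)\|\le\|c\|+\varepsilon$. Thus $h_Z$ satisfies the given instances of (H1) and (H2). It satisfies (H4) because $\Lambda\le B^\circ$ when $x'$ lies in $B^\circ$.

\smallskip\noindent\textit{Step 2: there are no new coincidences.}
Suppose that $a$ satisfies the two inequalities in a given instance of (H3), with $h_Z$ in place of $h$. The segment $aI_{h_Z(c)}$ has length greater than $10\delta$, and its endpoints are within $\delta$ of those of $I_{h_Z(c')}$. So the two segments overlap, and $a\in\Lambda$ by (ii). By (i) and \eqref{gap}, the element $\bar a=r(a)$ lies in $P(c,c')$. By the choice of $Z$,
\[
\bar a\,h_Z(c)=h_Z(\bar ac)=h_Z(c')\cdot(c'^{-1}\bar ac)\in h_Z(c')A .
\]
Therefore $u=\bar a^{-1}a\in\ker r$ moves both $o$ and $h_Z(c)o$ by at most $\delta$.

If $u$ were hyperbolic on $T$, its translation length would be at most $\delta$, and its axis would pass within $\delta/2$ of both points. Then $\|u^{-k}h_Z(c)\|\le2\delta$ for some $k\in\mathbb Z$. Applying $r$ would give $\|c\|\le2\delta$, which is false. So $u$ is elliptic, and its fixed set comes within $\delta/2$ of both points. Thus $u$ fixes an arc of $I_{h_Z(c)}$, and $u=1$ by (iii). Hence $a=\bar a\in P(c,c')$.

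\smallskip\noindent\textit{Step 3: the isomorphism.}
By saturation, some $h$ satisfies (H1)--(H4). It takes values in $B$ and is isometric, so $h(C)o$ is a subtree. For $c,c'\in C$ and $a,a'\in A$ we claim that
\begin{equation}\label{same}
ac=c'a'\iff ah(c)=h(c')a'.
\end{equation}
This is clear if $c,c'\in R$. Otherwise, by symmetry, we may assume that $c\notin R$. Either equality then implies $a\in P(c,c')$, the second by (H3). For such $a$, both $a$ and $c'^{-1}ac$ lie in $C\cap A$, so $h(c')^{-1}ah(c)=c'^{-1}ac$ by (H1). This proves \eqref{same}.

Consequently $aca'\mapsto ah(c)a'$ is a well-defined isometric bijection from $W=ACA$ to $W'=Ah(C)A$. Since $Co$ is a subtree, every reduced factorization of $aca'$ into two factors has the form $(ac_1a_1)(a_1^{-1}c_1^{-1}ca')$, with $c_1\in C$ and $a_1\in A$. The same holds for $h(C)$. So $W$ and $W'$ are hereditary, and the bijection is multiplicative in both directions. By Lemma \ref{present}(c), it extends to an isometric isomorphism $f_1:\langle W\rangle\to\langle W'\rangle$.

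The map $f_1$ fixes $W\cap R$, and hence fixes $\langle W\rangle\cap R$ by Lemma \ref{present}(a). By Lemma \ref{intrinsic}, $\langle W\rangle\cap R=\langle W'\rangle\cap R$. So $f_1$ and the identity of $R$ combine to a bijection $\langle W\rangle\cup R\to\langle W'\rangle\cup R$, to which Lemma \ref{present}(c) again applies. The resulting isomorphism shows that $(x,y)\sim(x',h(y))$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{thm}\label{elementary}
For an admissible generating set and every scale $\lambda$, we have $B_\lambda^\circ\prec M$.
\end{thm}

\begin{proof}
We prove the following statements for all scales at once, by induction on a formula $\varphi$ without coefficients.
\begin{itemize}
\item[(I)] If $x\sim x'$, then $M\models\varphi(x)$ if and only if $M\models\varphi(x')$.
\item[(II)] If $x$ is a tuple in $B^\circ$, then $B^\circ\models\varphi(x)$ if and only if $M\models\varphi(x)$.
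\end{itemize}
Both are clear for equations, and both pass to Boolean combinations. Let $\varphi(x)$ be $\exists y\,\psi(x,y)$, where (I) and (II) hold for $\psi$. Call $y\in M$ a \textit{witness} for $x$ if $M\models\psi(x,y)$. The set of witnesses for a given $x$ is internal.

\smallskip\noindent\textit{Claim 1. At any scale, if a tuple $x$ in $B^\circ$ has a witness in $B$, then it has one in $B^\circ$.}

Let $y\in B$ be a witness. If the claim fails, the internal set $\Omega$ of non-witnesses contains $B^\circ$. Proposition \ref{extend}, applied to $x\sim x$, gives $y'\in\Omega$ with $(x,y)\sim(x,y')$. This contradicts (I) for $\psi$.

\smallskip\noindent\textit{Claim 2. If a tuple $x$ in $B_\lambda$ has a witness, then it has one in $B_\lambda$.}

By transfer, there is a witness $y$ of least length $\mu=|y|$. Suppose that $y\notin B_\lambda$. Then $\mu$ is a scale, $x$ lies in $A_\mu$, and $y\in B_\mu$. By Claim 1 there is a witness $y^\circ\in B_\mu^\circ$. By Proposition \ref{shrink}, some automorphism $\alpha$ of $B_\mu^\circ$ fixes $x$ and satisfies $|\alpha(y^\circ)|<\mu/2$. By (II) for $\psi$ at the scale $\mu$, the element $\alpha(y^\circ)$ is again a witness. This contradicts the choice of $y$.

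\smallskip
The two claims and (II) for $\psi$ give (II) for $\varphi$. For (I), let $x\sim x'$ and $M\models\varphi(x)$. By Claim 2 there is a witness $y\in B$ for $x$. Proposition \ref{extend} gives $y'$ with $(x,y)\sim(x',y')$, and $y'$ is a witness for $x'$ by (I) for $\psi$. The converse follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Suppose that no constant works, and take an infinite $D\in{}^*\mathbb N$. By transfer there is a tuple $x$ in $M$ for which $\psi(x,y)$ has solutions, all of length greater than $D^2(1+\max|x_i|)$. At the scale $\lambda=D(1+\max|x_i|)$, the tuple $x$ lies in $A$ and no solution lies in $B$. This contradicts Theorem \ref{elementary}.
\end{proof}

Part (b) of the next theorem extends \cite[Thm.~3.11]{J} from Zariski-closed sets to positive formulas with any number of quantifiers.

\begin{thm}\label{strong}
Let $H\le G$ be non-elementary, let $K=K_G(H)$, and let $V\supseteq H$ be a definable subset of $G$.
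\begin{itemize}
\item[(a)] For every finite $U\subseteq C_G(K)$ there is $h\in H$ with $hU\subseteq V$.
\item[(b)] If $V$ is a subgroup, or is positively definable, then $C_G(K)\subseteq V$.
\end{itemize}
\end{thm}

\begin{proof}
Take the generating set given by Proposition \ref{action}, and $a_0,a_1\in H$ as in Lemma \ref{ah}(c). The group $C_G(K)$ contains $a_0$ and $a_1$, so it acts non-elementarily. A finite subgroup normalized by $C_G(K)$ centralizes a power of $a_0$. It therefore lies in $E(a_0)$, and hence in $K$. Thus we may take $K\in\mathcal F$, and use $a_0,a_1$ to build the rays $Y_{K,j}$.

Write $Y=Y_{K,1}$ and $g(t)=g_{K,1}(t)$. The stabilizer of $Y$ is $K$, and $\widetilde Y$ is the disjoint union of the cosets $g(t)A$. Let $\varphi$ define $V$. Since $g(1)\in{}^*H\subseteq{}^*V$, Theorem \ref{elementary} gives $B^\circ\models\varphi(g(1))$.

Let $u\in C_G(K)$. Apply Lemma \ref{twist} with $\phi=\mathrm{id}$, $\theta(a)=a$ and $\theta(g(t)a)=g(t)ua$ for $t>0$, $a\in A$. We obtain an automorphism of $B^\circ$ which fixes $G$ and sends $g(1)$ to $g(1)u$. By Theorem \ref{elementary}, $g(1)u\in{}^*V$. As this holds for all $u\in C_G(K)$, transfer gives (a). If $V$ is a subgroup, (b) follows at once.

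Now let $\varphi$ be positive. Put instead $\theta(g(t)a)=a$ for $t<1$, and $\theta(g(t)a)=g(t-1)ua$ for $t\ge1$. This maps $\widetilde Y$ onto itself. So Lemma \ref{twist} gives a surjective endomorphism of $B^\circ$ which fixes $G$ and sends $g(1)$ to $u$. Surjective homomorphisms preserve positive formulas. Hence $\varphi(u)$ holds in $B^\circ$, and therefore in $M$ and in $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Example \ref{ex}, (d) implies (a) and (b). Each of these implies (c). If (c) holds, apply Theorem \ref{strong}(b) to each set in the family. This gives $C_G(K)\le H$ for $K=K_G(H)$, and $H$ normalizes $K$ by definition.
\end{proof}

\section{Applications}\label{appl}

\subsection{Normal subgroups and free products}

\begin{proof}[Proof of Corollary \ref{normal}]
An infinite normal subgroup $N$ is non-elementary \cite[\S7]{Osin}. By its uniqueness, $K_G(N)$ is normal in $G$, so it equals $K$. Apply Theorem \ref{strong}(b) to $N$.
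\end{proof}

\begin{proof}[Proof of Corollary \ref{free}]
The action on the Bass--Serre tree is acylindrical \cite[Lem.~5.2]{MO}. A subgroup acting elementarily either fixes a vertex, or acts faithfully and cocompactly on a line. In the second case it is infinite cyclic or infinite dihedral. A definable subgroup acting non-elementarily is algebraic by Theorem \ref{main}, and for algebraic subgroups the assertion is \cite[Cor.~1.9]{J}.
\end{proof}

\subsection{Elementary embeddings}

For an infinite group $P$ with a given finite normal subgroup $K$, write $P^+=P\ast_K(K\times\langle t\rangle)$, where $t$ has infinite order. When $K=1$, the next lemma is closely related to Sela's theorem that free products preserve elementary equivalence \cite{S10}.

\begin{lem}\label{plus}
If $P\prec P_1$, then $P^+\prec P_1^+$.
\end{lem}

\begin{proof}
View $P^+$ as an HNN extension of $P$. Its Cayley graph with respect to $P\cup\{t\}$ is equivariantly quasi-isometric to the Bass--Serre tree, in which every edge has stabilizer $K$. The action is non-elementary, and it is acylindrical by \cite[Lem.~5.2]{MO}. Suppose that $e\in B\setminus A$ and that $K_e$ is finite. The fixed set of $K_e$ in the internal Bass--Serre tree passes at small distance from the base vertex and from its translate by $e$. It therefore contains an edge, so $K_e\le K$. Thus the generating set is admissible.

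Let $\mathcal U$ be any ultrafilter. By Theorem \ref{linear}, \L o\'s's theorem and the Tarski--Vaught test, the elements of finite length in $(P^+)^{\mathcal U}$ form an elementary submodel. By Britton's lemma this submodel is $(P^{\mathcal U})^+$. Hence $P^+\prec(P^{\mathcal U})^+$, and likewise for $P_1$.

By the Keisler--Shelah theorem \cite{Sh}, applied with constants for the elements of $P$, there are an ultrafilter $\mathcal U$ and an isomorphism $P^{\mathcal U}\to P_1^{\mathcal U}$ fixing $P$. It extends to an isomorphism $(P^{\mathcal U})^+\to(P_1^{\mathcal U})^+$ fixing $P^+$. So $P^+$ and $P_1^+$ satisfy the same sentences with coefficients in $P^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tarski}]
Use the notation of the proof of Theorem \ref{strong}, with $H=G$, so that $K=K_G(G)$. Theorem \ref{elementary} gives $G\prec B^\circ$. By Lemma \ref{plus}, $G^+\prec(B^\circ)^+$.

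Let $\mathbb F$ be the free group on letters $x_t$, for real $t>0$, and put $x_0=1$. Lemma \ref{twist}, with $\theta(g(t)a)=x_ta$, gives a homomorphism
\[
B^\circ\to P_Y\ast_K(K\times\mathbb F).
\]
It is an isomorphism, whose inverse fixes $P_Y$ and sends $x_t$ to $g(t)$. Passing to $(B^\circ)^+$ adds one letter to the infinite basis of $\mathbb F$. So every finite subset of $B^\circ$ is fixed by some isomorphism $B^\circ\to(B^\circ)^+$, and consequently $B^\circ\prec(B^\circ)^+$.

Both $G$ and $G^+$ are now elementary submodels of $(B^\circ)^+$. Therefore $G\prec G^+$.
\end{proof}

\end{document}
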